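\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[left=2.5cm,right=2.5cm,top=2.5cm,bottom=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\md}{\mathrm{d}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\RR}{\mathfrak{R}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
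\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}

\begin{document}

\title[Maxwell--Stefan limit for polyatomic gases]{Maxwell--Stefan limit with large variations of composition and temperature for a Boltzmann system of polyatomic gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the non-isothermal Maxwell--Stefan equations from the Boltzmann system for a mixture of polyatomic gases on the three-dimensional torus. Composition and temperature may vary by arbitrarily large amounts. For cut-off hard potentials and any initial datum within order $\eps$, the Knudsen number, of a local Maxwellian at rest with uniform pressure, the solution exists on a diffusive time interval independent of $\eps$. Its limit points solve the Maxwell--Stefan--Fourier system with the Chapman--Enskog coefficients. If the datum carries no sound waves, the barycentric velocity solves a Navier--Stokes equation with thermal and concentration stresses, and convergence holds over the lifespan of the regular macroscopic solution. The proof also covers monatomic hard spheres. For a single species it justifies the time dependent ghost effect equations without any smallness assumption.
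\end{abstract}

\maketitle

\section{Introduction}

This paper derives the equations of multi-component diffusion from the Boltzmann system for a mixture of $P$ polyatomic gases with a continuous internal energy variable \cite{DMS}. In the space homogeneous setting, the Cauchy problem for this system is solved in \cite{AGC}, propagation of $L^p$ norms is proven by Alonso and Pavi\'c-\v Coli\'c \cite{AC}, and a regularity theory for one species is given in \cite{AC2}. In the space dependent setting, solutions close to a global equilibrium are constructed in \cite{AL} and renormalized solutions in \cite{LN}.\\

One aim of this theory, named in \cite{AC}, is the rigorous derivation of macroscopic models. For a mixture the basic model is the Maxwell--Stefan law, which balances the gradient of each partial pressure against friction with the other species. It is expected when the Knudsen and Mach numbers have the same small order $\eps$ and time is of order $1/\eps$. Formal derivations can be found in \cite{Gio,BGS,ABSS}. The law is nonlinear, and its nonlinearity is seen only when the composition varies at order one. In that regime the formal expansion also predicts that gradients of temperature and concentration produce stresses as large as the viscous one. The limit then differs from the low Mach number limit of the Navier--Stokes equations. This is known as the ghost effect, see \cite{KGF,DEL,Sone} and, for mixtures, \cite{TA}.\\

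The rigorous results known to us are perturbative. For monatomic mixtures, Bondesan and Briant \cite{BB} treat the Maxwell--Stefan system, and Briant and Grec \cite{BG} the Fick system, with concentrations within order $\eps$ of constants. For a single monatomic gas, Huang, Wang, Wang and Yang \cite{HWWY} justify the limit near a one-dimensional diffusion wave of small strength. Esposito, Guo, Marra and Wu \cite{EGMW} obtain the stationary ghost effect equations in a bounded domain, for a wall temperature whose variation is small but independent of $\eps$.

Here the time dependent limit is proven in three dimensions with no restriction on the size of the variations. The masses and the numbers of internal degrees of freedom are arbitrary, and the kernels are the positive, frame invariant ones in the class of \cite{AC}. Theorem \ref{Th existence} gives a time of existence and bounds independent of $\eps$, for data that may contain sound waves and an initial layer. Theorem \ref{Th limit} shows that every limit point solves the Maxwell--Stefan--Fourier system \eqref{MS explicit}. For data without sound waves it also gives the momentum equation \eqref{NS explicit}, and convergence over the lifespan of the macroscopic solution. Local existence and uniqueness for the macroscopic system follow from the proof.\\

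Two difficulties are absent near a global equilibrium. First, the linearized operator is symmetric for the weight $1/M$, where $M$ is a local Maxwellian, and transport of this weight creates a cubic power of the velocity. We replace $M$ by the sum of $M$ and a small fixed multiple of a hotter global Maxwellian. This is a Hilbert space form of Caflisch's decomposition \cite{Caf}, related to the coercivity in modified weights of \cite{MZ}. Second, the usual energy estimate around $M$ allows growth at the rate $1/\eps$. We separate frequencies at $\kappa/\eps$, for a small $\kappa$. Above this level, collisions damp the solution at a rate of order $1/\eps^2$. Below it, the system is triangular up to errors of order $\kappa$: the slow variables can be estimated first, then the Chapman--Enskog remainder, and then the sound waves. The frequency splitting and the correction of the velocity by the diffusive fluxes follow Alazard's work on the Navier--Stokes equations \cite{Ala}, see also \cite{LST}. The use of operators commuting with the acoustic operator comes from M\'etivier and Schochet \cite{MS}. The decomposition around a local Maxwellian is a variant of that in \cite{LYY}.\\

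Sections \ref{Sec prelim} and \ref{Sec kernel} introduce the model, the spaces and the assumptions. Section \ref{Sec linearized} studies the linearized collision operator. The macroscopic system and the decomposition of the solution are described in Section \ref{Sec macro}. Section \ref{Sec linear} contains two linear estimates, which are combined in Section \ref{Sec uniform}. The main theorems are stated and proven in Section \ref{Sec limit}.

\section{Preliminaries: collision operator, scaled system and functional spaces}\label{Sec prelim}

\subsection{The collision operator}
The state of a molecule is $\xi=(i,v,I)$, with species $i\in\{1,\dots,P\}$, velocity $v\in\mathbb{R}^3$ and internal energy $I>0$. Species $i$ has a mass $m_i>0$ and a parameter $\alpha_i>-1$. A vector of distribution functions is regarded as one function of $\xi$. We write $\la f\ra=\int f\,\md\xi=\sum_i\int f_i\,\md v\,\md I$, and
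\[
m(\xi)=m_i,\qquad e(\xi)=\tfrac12m_i|v|^2+I .
\]
For $\xi$ and $\xi_*=(j,v_*,I_*)$ let $u=v-v_*$, $\mu_{ij}=m_im_j/(m_i+m_j)$ and $E_{ij}=\frac12\mu_{ij}|u|^2+I+I_*$. A collision with parameters $\sigma\in\mathbb{S}^2$ and $r,R\in[0,1]$ produces $\xi'=(i,v',I')$ and $\xi'_*=(j,v'_*,I'_*)$, where
\begin{equation}\label{rules}
\begin{aligned}
v'&=\frac{m_iv+m_jv_*}{m_i+m_j}+\frac{\sqrt{2\mu_{ij}RE_{ij}}}{m_i}\,\sigma,& I'&=r(1-R)E_{ij},\\
v'_*&=\frac{m_iv+m_jv_*}{m_i+m_j}-\frac{\sqrt{2\mu_{ij}RE_{ij}}}{m_j}\,\sigma,\quad& I'_*&=(1-r)(1-R)E_{ij}.
\end{aligned}
\end{equation}
Given collision kernels $\mathcal{B}_{ij}$, set
\[
\md\Gamma=\mathcal{B}_{ij}\,d_{ij}\,\md\sigma\,\md r\,\md R\,\md\xi_*\,\md\xi,\qquad d_{ij}=r^{\alpha_i}(1-r)^{\alpha_j}(1-R)^{\alpha_i+\alpha_j+1}\sqrt R .
\]
The kernels are micro-reversible. Thus $I^{\alpha_i}I_*^{\alpha_j}\md\Gamma$ is invariant under the exchange of the two molecules and under the exchange of primed and unprimed states \cite{DMS,AC}. The symmetrized vector valued collision operator is defined by
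\begin{equation}\label{weak form}
\la\varphi\,Q(f,g)\ra=\frac12\int f\,g_*\,(\varphi'+\varphi'_*-\varphi-\varphi_*)\,\md\Gamma .
\end{equation}
The primed terms define the gain part $Q^+$. One has $Q(f,f)=Q^+(f,f)-\nu[f]f$, where $\nu[f]=\int f_*\mathcal{B}_{ij}d_{ij}\,\md\sigma\,\md r\,\md R\,\md\xi_*$.

\subsection{The Boltzmann system in the diffusive scaling}
We study $F(t,x,\xi)\geq0$, $x\in\mathbb{T}^3$, solving
\begin{equation}\label{BE}
\eps\,\cT F=Q(F,F),\qquad \cT=\eps\,\pa_t+v\cdot\nabla,\qquad\nabla=\nabla_x .
\end{equation}
Let $1_i$ be the indicator of species $i$, and let $\psi=(1_1,\dots,1_P,e)$ and $\Psi=(\psi,mv)$. A function $f$ is called \emph{microscopic} if $\la\Psi f\ra=0$. Every $Q(f,g)$ is microscopic.

Macroscopic states are vectors $V=(n_1,\dots,n_P,\mathcal{E})\in\mathcal{U}=(0,\infty)^{P+1}$ of number densities and energy density. With $c_i=\alpha_i+5/2$, the temperature, pressures and mass density are
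\[
\theta=\frac{\mathcal{E}}{\sum_ic_in_i},\qquad p_i=n_i\theta,\qquad p=\sum_ip_i,\qquad\rho=\sum_im_in_i .
\]
Let $\omega_\vartheta=I^{\alpha_i}\exp(-e/\vartheta)$. The Maxwellian at rest is $M=M_V=C_in_i\theta^{-c_i}\omega_\theta$, with constants $C_i$ such that $\la\psi M_V\ra=V$. It satisfies $Q(M,M)=0$. The linearized operator is $L=L_V=2Q(M_V,\cdot)$. We denote by $\bP$ the projection onto $M\operatorname{span}\Psi$ along the microscopic functions, and $\bP^\perp=1-\bP$.

\subsection{Functional spaces}
Let $\nu=(1+e)^{\gamma_i/2}$, with $\gamma_i$ given in Section \ref{Sec kernel}, and define
\[
\cH_\vartheta=L^2(\md\xi/\omega_\vartheta),\qquad\cH^\pm_\vartheta=L^2(\nu^{\pm1}\md\xi/\omega_\vartheta).
\]
Multiplication by a polynomial maps $\cH^-_\vartheta$ into $\cH^+_{\vartheta'}$ if $\vartheta<\vartheta'$. The product of $M_V$ with a polynomial is a smooth function of $V$ with values in $\cH_\vartheta^+$ on the set $\{\theta<2\vartheta\}$.

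A temperature $\Theta$ is fixed throughout, and the index $\vartheta$ is omitted when $\vartheta=\Theta$. The norms of $H^k(\mathbb{T}^3;\cH)$ and $H^k(\mathbb{T}^3;\cH^\pm)$ are $\|\cdot\|_k$ and $\|\cdot\|_{k,\pm}$. For macroscopic quantities, $\|\cdot\|_k$ is the usual Sobolev norm. The $L^2(0,T)$ norms in time of these norms are $\tn{\cdot}_k$ and $\tn{\cdot}_{k,\pm}$, and $\sup$ is taken over $[0,T]$. Solutions are sought in
\[
\cX_T=C([0,T];H^3(\mathbb{T}^3;\cH))\cap L^2(0,T;H^3(\mathbb{T}^3;\cH^+)).
\]

The letter $\Phi$ stands for any smooth function of $V$ with values in matrices, in $\cH^+$, or in bounded operators between the spaces above. We will consider fields $V$ such that
\begin{equation}\label{hyp V}
V(t,x)\in\cK,\qquad\|V(t)\|_{W^{2,4}}\leq\Lambda,
\end{equation}
where $\cK$ is a compact subset of $\{V\in\mathcal{U}:\theta<\Theta\}$. Constants denoted by $C_0$ depend only on $\cK$, $\Lambda$, $\Theta$ and the model. Constants $C(\cdots)$ may depend also on the listed quantities. Sobolev embeddings give
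\begin{equation}\label{products}
\|\Phi\phi\|_k\leq C_0\|\phi\|_k\quad(|k|\leq2),\qquad\|[\pa^\beta,\Phi]\phi\|_0\leq C\|\phi\|_{|\beta|-1},
\end{equation}
with $C=C_0$ if $|\beta|\leq2$, and $C=C(\|V\|_3)$ if $|\beta|=3$.

For $\eps\leq\kappa\leq1$ let $\ell=\eps/\kappa$. Let $J$ be the Fourier multiplier with symbol $\jmath(\ell|k|)$, where $0\leq\jmath\leq1$ is smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $J^c=1-J$. Then
\begin{equation}\label{Bernstein}
\eps\|J\phi\|_{k+1}\leq3\kappa\|J\phi\|_k,\qquad\|J^c\phi\|_k\leq\ell\|J^c\phi\|_{k+1},
\end{equation}
and, for $k=0,1,2$,
\begin{equation}\label{commutator}
\ell^{-1}\|[J,\Phi]\phi\|_k+\|[J,\Phi]\phi\|_{k+1}\leq C(\|V\|_3)\|\phi\|_k .
\end{equation}
To see \eqref{commutator}, note that multiplication by $\Phi(V(\cdot-h))-\Phi(V)$ has norm at most $C(\|V\|_3)|h|$ on $H^k$. The kernels of $J$ and $\nabla J$ have first absolute moments $O(\ell)$ and $O(1)$, and $\nabla[J,\Phi]=[\nabla J,\Phi]-(\nabla\Phi)J$.

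\section{Assumptions on the collision kernel}\label{Sec kernel}

As in \cite{AGC,AC}, we assume
\begin{equation}\label{kernel}
b_{ij}(\hat u\cdot\sigma)\,\tilde b^{lb}_{ij}(r,R)\,E_{ij}^{\gamma_{ij}/2}\leq\mathcal{B}_{ij}\leq b_{ij}(\hat u\cdot\sigma)\,\tilde b^{ub}_{ij}(r,R)\,E_{ij}^{\gamma_{ij}/2},\qquad\gamma_{ij}=\gamma_{ji}\in[0,2],
\end{equation}
with $\hat u=u/|u|$, $b_{ij}\in L^1(-1,1)$ and $\tilde b^{ub}_{ij}\in L^1(d_{ij}\,\md r\,\md R)$. Set $\gamma_i=\max_j\gamma_{ij}$. Since $c\,e-Ce_*\leq E_{ij}\leq e+e_*$ and $E_{ij}\geq I_*$, one has
\begin{equation}\label{frequency}
\int\mathcal{B}_{ij}d_{ij}\,\md\sigma\,\md r\,\md R\leq C(\nu+\nu_*),\qquad c\,\nu\leq\nu[M_V]\leq C\nu,
\end{equation}
locally uniformly in $V$.

We add two conditions. First, $\mathcal{B}_{ij}$ depends on $(v,v_*,\sigma)$ only through $|u|$ and $\hat u\cdot\sigma$. Hence $Q$ commutes with translations and orthogonal transformations of $v$. Second, $b_{ij}$ and $\tilde b^{lb}_{ij}$ are positive almost everywhere. Then the solutions of $\phi'+\phi'_*=\phi+\phi_*$, $\Gamma$-almost everywhere, are exactly the elements of $\operatorname{span}\Psi$ \cite{DMS,Ber}. This gives the linearized $H$-theorem: $L$ is symmetric for the weight $1/M$, and for $f=M\phi\in\cH_\theta^+$,
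\begin{equation}\label{H theorem}
-\la fLf/M\ra=\frac14\int MM_*(\phi'+\phi'_*-\phi-\phi_*)^2\,\md\Gamma\geq0,
\end{equation}
with equality only if $f=\bP f$.

\begin{remark}[Monatomic gases]\label{Rem mono}
The kernel is used only through the symmetries above, \eqref{frequency}, \eqref{H theorem}, and the case $\vartheta=\theta$ of Lemma \ref{Lem tails}. For monatomic hard spheres, with $I$ suppressed and $c_i=3/2$, these facts are classical. Compactness is proven in \cite{Grad} for one species and in \cite{BGPS} for mixtures, and uniformity in $V$ follows by scaling. All results below therefore hold for hard spheres as well.
\end{remark}

\section{Towards the uniform estimate: the linearized collision operator}\label{Sec linearized}

\subsection{Bilinear estimate and compactness}
The first lemma is the polyatomic version of an estimate from \cite{GPS}.

\begin{lemma}\label{Lem bilinear}
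Locally uniformly in $\vartheta>0$, both $Q$ and $Q^+$ satisfy
\begin{equation}\label{bilinear}
\|Q(f,g)\|_{\cH^-_\vartheta}\leq C\big(\|f\|_{\cH^+_\vartheta}\|g\|_{\cH_\vartheta}+\|f\|_{\cH_\vartheta}\|g\|_{\cH^+_\vartheta}\big).
\end{equation}
\end{lemma}

\begin{proof}
Write $\omega=\omega_\vartheta$. By the Cauchy--Schwarz inequality and the invariance of $\omega\omega_*\md\Gamma$, each of the four terms in \eqref{weak form} is at most
\[
\Big(\int\frac{f^2g_*^2}{\omega\omega_*}\,\md\Gamma\Big)^{1/2}\Big(\int\omega\omega_*\varphi^2\,\md\Gamma\Big)^{1/2}.
\]
Apply \eqref{frequency} to both factors, and use the duality between $\cH_\vartheta^-$ and $L^2(\nu\omega\,\md\xi)$.
\end{proof}

Write $L=-\nu[M]+K$ and $K=K_1+K_2-K_3$, where
\[
\la\varphi K_lf\ra=\int fM_*\,\varphi(\zeta_l)\,\md\Gamma,\qquad(\zeta_1,\zeta_2,\zeta_3)=(\xi',\xi'_*,\xi_*).
\]
Under other assumptions on the kernel, compactness of $K$ on $\cH_\theta$ is proven in \cite{Ber}. We need a weaker property, but in several weights. Let $\mathbf{1}_N$ be the indicator of $\{e\leq N\}$.

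\begin{lemma}\label{Lem tails}
If $\theta<2\vartheta$, each $K_l:\cH^+_\vartheta\to\cH^-_\vartheta$ is compact. Moreover $K_l-\mathbf{1}_NK_l\mathbf{1}_N\to0$ in norm as $N\to\infty$, locally uniformly in $(V,\vartheta)$.
\end{lemma}

\begin{proof}
Take first $\vartheta=\theta$, and write $\zeta=\zeta_l$. Under the finite measure $MM_*\md\Gamma$, the pair $(\xi,\zeta)$ has a symmetric law with marginals $\mathsf{m}=\nu[M]M\,\md\xi$. The operator $K_l$ corresponds to the form $\int\phi(\xi)\varphi(\zeta)MM_*\md\Gamma$ on $L^2(\mathsf{m})$. If an event has conditional probability at most $\delta$ given any $\xi$, the restriction of this form to the event has norm at most $\sqrt\delta$, by the Cauchy--Schwarz inequality. By \eqref{kernel} and \eqref{frequency}, the conditional density of $(\xi_*,\sigma,r,R)$ given $\xi$ is at most
\begin{equation}\label{conditional}
C(1+e_*)\,M_*\,b_{ij}(\hat u\cdot\sigma)\,\tilde b^{ub}_{ij}\,d_{ij}.
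\end{equation}

\subsection*{Step 1 (large energies)}
Consider the event $e(\zeta)\geq\max\{e,N\}$. Its part where $e_*\geq\sqrt N$ has small conditional probability. On the rest, $\zeta$ is $\xi'$ or $\xi'_*$, and $e\geq N-\sqrt N$, so that $E_{ij}\geq cN$ for large $N$. The other outgoing molecule has energy at most $e_*\leq\sqrt N$. By \eqref{rules}, $\min\{r,1-r\}(1-R)\leq C/\sqrt N$. Thus \eqref{conditional} shows that the conditional probability of the event tends to zero, uniformly in $\xi$. The event $e\geq\max\{e(\zeta),N\}$ is treated by symmetry. This proves the convergence in norm.

\subsection*{Step 2 (bounded energies)}
The map $(\sigma,r,R)\mapsto(\sqrt R\,\sigma,r(1-R))$ sends $b_{ij}\tilde b^{ub}_{ij}d_{ij}$ to an integrable density, which is fixed up to a rotation. The variable $\xi'$ is obtained from this one by a translation and a dilation with Jacobian $cE_{ij}^{5/2}\geq cI_*^{5/2}$. The same argument applies to $\xi'_*$. By \eqref{conditional}, the conditional laws of $\zeta$ given $\xi$ are therefore absolutely continuous with respect to Lebesgue measure, uniformly in $\xi$.

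Let $k(\xi,\cdot)$ be their densities with respect to $\mathsf{m}$. The set $\{k(\xi,\cdot)>N'\}$ has $\mathsf{m}$-measure at most $1/N'$, and on $\{e\leq N\}$ the two finite measures $\mathsf{m}$ and $\md\xi$ are equivalent. So the event $\{e(\zeta)\leq N,\ k>N'\}$ has uniformly small conditional probability for large $N'$. Hence $\mathbf{1}_NK_l\mathbf{1}_N$ is a norm limit of Hilbert--Schmidt operators.

\subsection*{Step 3 (other weights)}
Choose $\vartheta'>\theta/2$ so that $1/\vartheta$ is a nontrivial convex combination of $1/\theta$ and $1/\vartheta'$. The proof of Lemma \ref{Lem bilinear} shows that $K_l$ is bounded for the index $\vartheta'$. Interpolation of weighted $L^2$ spaces then extends Step 1 to $\vartheta$. Step 2 extends because all the weights are equivalent on $\{e\leq N\}$.
\end{proof}

\subsection{Inversion and coercivity}

\begin{proposition}\label{Prop coercive}\

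\begin{itemize}
\item[(a)] On the set $\{\theta<2\vartheta\}$, $L$ is an isomorphism between the microscopic subspaces of $\cH^+_\vartheta$ and $\cH^-_\vartheta$, and $L^{-1}$ is smooth in $V$.
\item[(b)] Let $\cM=M_V+\eta\,\omega_\Theta$. There are $c,\eta_0>0$, and a function $\delta(\eta)\to0$ as $\eta\to0$, such that for $V\in\cK$, $0<\eta\leq\eta_0$ and $f\in\cH^+$,
\begin{equation}\label{coercivity}
-\la fLf/\cM\ra\geq c\,\|\bP^\perp f\|^2_{\cH^+}-\delta(\eta)\,|\la\Psi f\ra|^2 .
\end{equation}
\end{itemize}
\end{proposition}

\begin{proof}
(a) By Lemma \ref{Lem tails}, $L:\cH^+_\vartheta\to\cH^-_\vartheta$ is Fredholm of index zero. If $\vartheta\leq\theta$, its kernel is $M\operatorname{span}\Psi$ by \eqref{H theorem}, so its range is the whole microscopic subspace. If $\vartheta>\theta$, the range is closed and contains the microscopic functions in $\cH^-_\theta$. By density it is again the microscopic subspace, and the index determines the kernel. Smoothness follows from Lemma \ref{Lem bilinear}.

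(b) We first claim that $-\la fLf/\cM\ra\geq c\la\nu f^2/\cM\ra$ for microscopic $f$ and small $\eta$. The pointwise identity
\[
\frac{f^2}{\cM}=\min_{f=f^a+f^b}\Big(\frac{(f^a)^2}{M}+\frac{(f^b)^2}{\eta\,\omega_\Theta}\Big)
\]
shows that the norm of an operator from $L^2(\nu/\cM)$ to $L^2(\nu^{-1}/\cM)$ is at most the larger of its norms for $M$ and for $\omega_\Theta$. Hence $K-\mathbf{1}_NK\mathbf{1}_N\to0$ in this norm, uniformly in $\eta$ and $V\in\cK$.

If the claim fails, there are $V_n\to V$, $\eta_n\to0$ and microscopic $f_n$ such that
\[
\la\nu[M_{V_n}]f_n^2/\cM_n\ra=1,\qquad\liminf\,\la f_nK_{V_n}f_n/\cM_n\ra\geq1 .
\]
Since $\cM_n\leq C\omega_\Theta$, a subsequence converges weakly in $\cH^+$ to a microscopic $f$. On each set $\{e\leq N\}$, $\cM_n/M\to1$ uniformly, so $\la\nu[M]f^2/M\ra\leq1$. The uniform convergence just proven, the compactness of $\mathbf{1}_NK\mathbf{1}_N$ and its continuity in $V$ give $\la fKf/M\ra\geq1$. Thus $f\neq0$ and $\la fLf/M\ra\geq0$, which contradicts \eqref{H theorem}.

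For general $f$ write $\bP f=M\beta\cdot\Psi$. Since $Lf=L\bP^\perp f$ is microscopic,
\[
|\la\bP f\,Lf/\cM\ra|=|\la(1-M/\cM)\,\beta\cdot\Psi\,Lf\ra|\leq C|\beta|\,\|\bP^\perp f\|_{\cH^+}\big\la\nu\omega_\Theta(1-M/\cM)^2|\Psi|^2\big\ra^{1/2}.
\]
The last factor tends to zero with $\eta$, uniformly on $\cK$. Combine this with the claim for $\bP^\perp f$.
\end{proof}

\subsection{Solutions for a fixed Knudsen number}

\begin{lemma}\label{Lem local}
Fix $\eps$. Let $0\leq F_0\in H^3(\mathbb{T}^3;\cH)$ satisfy $\nu[F_0]\geq c\nu$ for some $c>0$. For small $T$, \eqref{BE} has a unique solution in $\cX_T$ with datum $F_0$, and it is nonnegative. It can be continued uniquely as long as its $\cX_T$ norm stays bounded and $\nu[F]/\nu$ stays bounded away from zero.
\end{lemma}

\begin{proof}
We take $\eps=1$ to lighten the notation. Truncation in $\xi$ and mollification in $x$ give $\bar F\geq0$ with $\|F_0-\bar F\|_3\leq\delta$ and $|\pa_x^\beta\bar F|\leq C_\beta\mathbf{1}_N\omega_\Theta$. The equation for $h=F-\bar F$ is
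\[
(\cT+\nu[\bar F])h=\bar Kh+Q(h,h)+Q(\bar F,\bar F)-v\cdot\nabla\bar F,\qquad\bar Kh=2Q^+(\bar F,h)-\bar F\nu[h].
\]
The function $\nu[\bar F]/\nu$ is bounded below, and bounded in $H^3_x$, uniformly in $\xi$ and in small $\delta$. Energy estimates, by induction on the order of the derivative, show that $(\cT+\nu[\bar F])h=S$ implies $\|h\|_{\cX_T}\leq C(\|h(0)\|_3+\tn{S}_{3,-})$, with $C$ independent of $\delta$.

The operator $\bar K$ and its derivatives in $x$ are dominated by multiples of $K_1+K_2+K_3$ at temperature $\Theta$. By Lemma \ref{Lem tails}, $\|\bar Kh\|_{3,-}\leq\delta\|h\|_{3,+}+C_\delta\|h\|_3$. By Lemma \ref{Lem bilinear}, $Q$ is bounded from $\cX_T\times\cX_T$ to $L^2(0,T;H^3(\cH^-))$. We obtain a contraction on a ball of radius $C\delta$ in $\cX_T$ by choosing $\delta$, and then $T$, small. Every solution lies in this ball for a short time, which gives uniqueness.

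Let $F_-=\max\{-F,0\}$. Then $Q^+(F,F)\geq-2Q^+(\bar F+|h|,F_-)$ and $\nu[F]\geq c\nu/2$. Testing the equation with $F_-/\omega_\Theta$ and using the same two lemmas gives $\frac{\md}{\md t}\|F_-\|_0^2\leq C_\delta(1+\|h\|^2_{2,+})\|F_-\|_0^2$. Hence $F_-=0$.

Finally, suppose that the norm stays bounded on $[0,T^*)$. Then $(\cT+\nu)F\in L^2(0,T^*;H^3(\cH^-))$, so $F\in\cX_{T^*}$ and the construction can be restarted at $T^*$.
\end{proof}

\section{The macroscopic system and the decomposition of the solution}\label{Sec macro}

From now on, a prime denotes the derivative with respect to $V$, and repeated indices $k,l\in\{1,2,3\}$ are summed.

\subsection{Acoustic variables and transport coefficients}
Define
\[
Z=(n_1,\dots,n_P,\mathcal{E}+p),\qquad a=\frac1{p'\cdot Z},\qquad\chi=\frac1\theta\,(a\,p'\cdot\psi,\ mv),\qquad A=\operatorname{diag}(a,\rho,\rho,\rho).
\]
Here $p'\cdot Z=p\,(1+\pa_{\mathcal{E}}p)>0$. For $y=(q,w)\in\mathbb{R}\times\mathbb{R}^3$, the function $M\chi\cdot y$ is the variation of $M$ with pressure $q$ and velocity $w$, at fixed composition and specific entropy. The acoustic operator is $\cA y=(\dv w,\nabla q)$.

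Let $\Sigma=\la M\psi\otimes\psi\ra^{-1}$. Then $M'X=M\psi\cdot\Sigma X$ for $X\in\mathbb{R}^{P+1}$. Gaussian integration gives $\la mv_kv_l\psi M\ra=\theta Z\delta_{kl}$, and differentiating $p=\la mv_1^2M\ra$ gives $p'=\theta\Sigma Z$. It follows that
\begin{equation}\label{moments}
\begin{gathered}
\la\psi\,M\chi\cdot y\ra=qaZ,\qquad\la v\psi\,M\chi\cdot y\ra=Zw,\\
\la mv\otimes v\,M\chi\cdot y\ra=q\,\mathrm{Id},\qquad\theta\la\chi\,M\chi\cdot y\ra=Ay .
\end{gathered}
\end{equation}
Suppose that a field $V(x)$ has uniform pressure. Then $\nabla Z=\nabla V$ and $p'\cdot\nabla V=0$, and therefore
\begin{equation}\label{isobaric}
v\cdot\nabla M\ \text{is microscopic},\qquad\theta\la\chi\,v\cdot\nabla(M\chi\cdot y)\ra=\cA y .
\end{equation}

The Chapman--Enskog functions are $G_k=L^{-1}\bP^\perp(v_kM')$ and $H_k=L^{-1}\bP^\perp(v_kM\chi)$. By Proposition \ref{Prop coercive}(a) with $\vartheta=\Theta/2$, their products with polynomials are of type $\Phi$. For fields $V$ and $y$, set
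\begin{equation}\label{f1 f2}
\cG=G_k\pa_kV,\qquad f_1=M\chi\cdot y+\cG,\qquad f_2=L^{-1}\big(\bP^\perp(v\cdot\nabla f_1)-Q(f_1,f_1)\big).
\end{equation}
For polynomials let $\{\phi,\varphi\}=-\la\phi\,L^{-1}\bP^\perp(M\varphi)\ra$. By \eqref{H theorem}, this form is symmetric and nonnegative, with kernel $\operatorname{span}\Psi$. Define the matrices
\[
D=\{v_1\psi,v_1\psi\}\Sigma,\quad B_{kl}=\theta\{v_k\chi,v_l\chi\},\quad\Pi=1-aZ\otimes p',\quad\tilde D=\Pi D\Pi+1-\Pi .
\]
Isotropy gives $\la v\psi\,\cG\ra=-D\nabla V$.

\begin{lemma}\label{Lem elliptic}
The matrix $\Sigma\tilde D$ is symmetric and positive definite. So is $B_{kl}s_ks_l$ for every $s\in\mathbb{R}^3\setminus\{0\}$.
\end{lemma}

\begin{proof}
Since $p'=\theta\Sigma Z$, $\Pi$ is the $\Sigma$-orthogonal projection onto $\{p'\cdot X=0\}$. Suppose that $\Sigma DX\cdot X=0$. Then $v_1\psi\cdot\Sigma X\in\operatorname{span}\Psi$, so $M'X=c\,mM$ for a constant $c$. Hence $p'\cdot X=c\rho\theta$, which vanishes only if $X=0$. This proves the first statement.

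If $B_{kl}s_ks_l\,y\cdot y=0$, then $(v\cdot s)\chi\cdot y\in\operatorname{span}\Psi$. The cubic terms force $q=0$. The quadratic form $(v\cdot s)(v\cdot w)$ has rank at most two, so it is a multiple of $|v|^2$ only if $w=0$.
\end{proof}

\subsection{The macroscopic system}
The unknowns are $V$, the barycentric velocity $w$ and a scalar $\pi$. The equations are
\begin{gather}
\pa_tV+\dv(Zw-D\nabla V)=0,\qquad\nabla p(V)=0,\label{MS}\\
\pa_t(\rho w)+\dv\la mv\otimes v\,f_2\ra+\nabla\pi=0,\label{NS}
\end{gather}
where $f_2$ is evaluated at $y=(0,w)$. A solution of \eqref{MS} on $[0,T]$ is called \emph{regular} if $V$ takes values in a compact subset of $\mathcal{U}$, and
\[
V\in L^\infty_tH^3\cap L^2_tH^4,\qquad w\in L^\infty_tH^2\cap L^2_tH^3,\qquad\pa_tw\in L^2_tL^2 .
\]
The next lemma puts the system in its physical form.

\begin{lemma}\label{Lem form}
Define the species velocities $u_i$ by $n_iu_i=(Zw-D\nabla V)_i$, so that $\rho w=\sum_im_in_iu_i$. Then \eqref{MS} reads
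\begin{equation}\label{MS explicit}
\begin{gathered}
\pa_tn_i+\dv(n_iu_i)=0,\qquad\nabla p_i+\tau_i\nabla\theta=\sum_{j\neq i}k_{ij}(u_j-u_i),\\
\pa_t\mathcal{E}+\dv\Big(\sum_i\big((c_i+1)p_i+\theta\tau_i\big)u_i-\lambda\nabla\theta\Big)=0,
\end{gathered}
\end{equation}
and, after a change of $\pi$, \eqref{NS} reads
\begin{equation}\label{NS explicit}
\pa_t(\rho w)+\dv\Big(\rho w\otimes w-\mu(\nabla w+\nabla w^T)+\sum_{b}\sigma_b\nabla^2V_b+\sum_{b,d}\sigma_{bd}\nabla V_b\otimes\nabla V_d\Big)+\nabla\pi=0 .
\end{equation}
All coefficients are smooth functions of $V$. Moreover $k_{ij}=k_{ji}$, $\sum_i\tau_i=0$, $\lambda>0$, $\mu>0$, and $\sum_{i\neq j}k_{ij}|u_i-u_j|^2>0$ unless all the $u_i$ coincide.
\end{lemma}

\begin{proof}
Let $\phi_0=v_1(e/\theta-c_i-1)$, $\phi_j=v_11_j/n_j$ and $\Omega_{bd}=\{\phi_b,\phi_d\}$ for $0\leq b,d\leq P$. The kernel of $\Omega$ is spanned by $(0,m_1n_1,\dots,m_Pn_P)$. From $\theta\,v_1\pa_1M=M(\phi_0\pa_1\theta+\sum_j\phi_j\pa_1p_j)$ we get
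\[
\theta(u_i-w)=-\Omega_{i0}\nabla\theta-\sum_j\Omega_{ij}\nabla p_j ,
\]
and the energy flux is $\sum_i(c_i+1)p_iu_i-\Omega_{00}\nabla\theta-\sum_j\Omega_{0j}\nabla p_j$. The block $(\Omega_{ij})_{i,j\geq1}$ is positive definite on the vectors with zero sum. Let $\mathsf{K}$ be the inverse of its compression to this subspace, extended by zero on constant vectors. Applying $\mathsf{K}$ to the last display gives \eqref{MS explicit} with
\[
k_{ij}=-\theta\,\mathsf{K}_{ij},\qquad\tau_i=\sum_j\mathsf{K}_{ij}\Omega_{j0},\qquad\lambda=\Omega_{00}-\sum_j\Omega_{0j}\tau_j=\Omega(1,-\tau)\cdot(1,-\tau)>0 .
\]

For the stress, fix $(t,x)$ and let $\pa_w=w\cdot\nabla_v$, so that $f_1=-\pa_wM+\cG$. Translate the identities $Q(M,M)=0$ and $2Q(M,\cG)=v\cdot\nabla M$ in the direction $w$, and differentiate. This is allowed for $\cG$ by the implicit function theorem and Proposition \ref{Prop coercive}(a). We obtain
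\[
2Q(\pa_wM,\pa_wM)=-L\pa_w^2M,\qquad2Q(\pa_wM,\cG)=\pa_w(v\cdot\nabla M)-L\pa_w\cG .
\]
Also $-v\cdot\nabla(\pa_wM)=\theta^{-1}mM\,v\otimes v:\nabla w-\pa_w(v\cdot\nabla M)+w\cdot\nabla M$. Hence
\[
f_2=\tfrac12\bP^\perp\pa_w^2M-\pa_w\cG+L^{-1}\bP^\perp\big(\theta^{-1}mM\,v\otimes v:\nabla w+v\cdot\nabla\cG-Q(\cG,\cG)\big).
\]
Take the moment $mv\otimes v$, modulo multiples of the identity. The first term gives $\rho w\otimes w$. The second gives zero, because $\la mv\,\cG\ra=0$. By isotropy, the third gives the remaining terms of \eqref{NS explicit}, with $\mu=\theta^{-1}\{mv_1v_2,mv_1v_2\}$.
\end{proof}

For a field $V$ define
\begin{equation}\label{def d}
\begin{gathered}
\mathfrak{p}[V]=-\frac{\int\nabla(ap')\cdot D\nabla V\,\md x}{\int a\,\md x},\qquad d[V]=a\big(p'\cdot\dv(D\nabla V)-\mathfrak{p}[V]\big),\\
y_*[V]=\big(0,\nabla\Delta^{-1}d[V]\big).
\end{gathered}
\end{equation}
The function $d[V]$ has mean zero. Multiplying \eqref{MS} by $ap'$, one sees that its solutions satisfy $\dot p=\mathfrak{p}[V]$ and $\dv w=d[V]$.

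\subsection{Decomposition of the solution}\label{Sec decomposition}
Let $F\in\cX_T$ solve \eqref{BE}. Given a number $\bar p>0$, there is a unique pair $(V,q)$ with
\[
\la\psi F\ra=V+\eps qaZ(V),\qquad p(V)=\bar p .
\]
Indeed, the mole fractions of $V$ are those of $F$, and together with $\bar p$ they determine $\mathcal{E}$. Then $1+\eps qa=(\la eF\ra+\bar p)/(\mathcal{E}+\bar p)$, which determines the $n_i$. One finds that $\eps q=p(\la\psi F\ra)-\bar p$. Define $w$ by $\la mvF\ra=\eps\rho(V)w$, and let $y=(q,w)$. Then $(V,\eps y)$ is a smooth function of $(\la\Psi F\ra,\bar p)$.

We choose $\bar p(t)$ as the solution of the ordinary differential equation $\dot{\bar p}=\mathfrak{p}[V]$, whose right-hand side is continuous in $t$ and smooth in $\bar p$. By \eqref{moments},
\begin{equation}\label{decomposition}
F=M_V+\eps f,\qquad f=f_1+\eps g,\qquad g\ \text{microscopic}.
\end{equation}
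By \eqref{isobaric}, $Lf_1=v\cdot\nabla M$. So \eqref{BE} becomes $\pa_tM+\cT f=Lg+Q(f,f)$. We take the moments $\psi$ and $\theta\chi$ of this equation, and its projection $\bP^\perp$. With $z=y-y_*[V]$, the result is
\begin{gather}
\pa_t(V+\eps qaZ)+\dv\la v\psi f\ra=0,\qquad\la v\psi f\ra=Zw-D\nabla V+\eps\la v\psi g\ra,\label{eq cons}\\
A\pa_ty+\eps^{-1}\cA z+\theta\la\chi\,v\cdot\nabla g\ra+\theta\la\chi\,\pa_t(M\chi)\cdot y\ra=0,\label{eq y}\\
Lg=\bP^\perp\cT f-Q(f,f).\label{eq g}
\end{gather}
Next apply $\Pi$ to \eqref{eq cons}. We have $\Pi Z=0$ and $\Pi\pa_tV=\pa_tV-aZ\mathfrak{p}[V]$. Moreover $(1-\Pi)\Delta V$ is quadratic in $\nabla V$, because $\Delta p(V)=0$. Hence
\begin{equation}\label{eq V}
\pa_tV-\tilde D\Delta V=\Phi\nabla V\nabla V+aZ\mathfrak{p}[V]-w\cdot\nabla V-\eps q\,\Phi\pa_tV-\eps\,\Pi\dv\la v\psi g\ra .
\end{equation}
Solutions of \eqref{MS} satisfy \eqref{eq V} with $\eps=0$.

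\section{Estimates on two linear problems}\label{Sec linear}

In this section $T\leq1$, and $V$ is a given field that satisfies \eqref{hyp V} and
\begin{equation}\label{hyp Vt}
(\sqrt T+\eps)\,\tn{\pa_tV}_2\leq1 .
\end{equation}

\subsection{The kinetic problem}
The first lemma concerns solutions whose conserved moments have no low frequencies. Its first step is a space-time Fourier version of Guo's method of macroscopic equations \cite{Guo}.

\begin{lemma}\label{Lem kinetic}
Let $h\in C([0,T];L^2(\cH))\cap L^2(0,T;L^2(\cH^+))$ solve $\eps\cT h-L_Vh=S$. Assume that the Fourier coefficients of $\la\Psi h\ra$ vanish for $|k|<\kappa/\eps$. If $\eps$ is small, depending on $C_0$ and $\kappa$, then
\begin{equation}\label{kinetic L2}
\eps\sup\|h\|_0+\tn{h}_{0,+}\leq C(\kappa)\big(\eps\|h(0)\|_0+\tn{S}_{0,-}\big).
\end{equation}
If $h$ is microscopic and smooth in $x$, then
\begin{equation}\label{kinetic H2}
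\eps\sup\|h\|_2+\tn{h}_{2,+}\leq C_0\big(\eps\|h(0)\|_2+\tn{S}_{2,-}\big).
\end{equation}
\end{lemma}

\begin{proof}
Write $\bP h=M\beta\cdot\Psi$ and $h^\perp=\bP^\perp h$, and set $X=\eps\sup\|h\|_0+\tn{h^\perp}_{0,+}$.

\subsection*{Step 1 (macroscopic part)}
Let $(\varphi_n)$ be a basis of the space spanned by $\Psi$ and the $v_k\Psi$. Let $(\varphi_n^*(V))$ be the dual basis of this space for the product $\la M\phi\varphi\ra$. Test the equation with $\varphi_n^*/\eps$, multiply by $\varphi_n$ and sum over $n$. This gives the finite dimensional system
\[
\cT(\beta\cdot\Psi)=\eps\pa_ts_0+\pa_ks_k+s,\qquad s=\sum_n\varphi_n\big\la\eps^{-1}\varphi^*_n(Lh^\perp+S)+h\,\cT\varphi_n^*\big\ra,
\]
where $s_0,\dots,s_3$ are moments of $h^\perp$. By \eqref{hyp V} and \eqref{hyp Vt}, $\eps\tn{s}_0\leq C_0(X+\tn{S}_{0,-})$.

Extend all functions by zero outside $[0,T]$, and take the Fourier transform in $(t,x)$. The polynomial $(\eps\tau+v\cdot k)\,\hat\beta\cdot\Psi$ vanishes only if one of its two factors does. By homogeneity its norm is at least $c(\eps|\tau|+|k|)|\hat\beta|$. Therefore
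\[
|\hat\beta|\leq C\sum_{l=0}^3|\hat s_l|+C\,\frac{|\hat s|+\eps|\hat b_0(k)|+\eps|\hat b_T(k)|}{\eps|\tau|+|k|},
\]
where $b_0$ and $b_T$ are moments of $h(0)$ and $h(T)$. Note that $\int\eps^2(\eps^2\tau^2+|k|^2)^{-1}\md\tau=\pi\eps/|k|$.

Since $\beta=\Phi\la\Psi h\ra$, the assumption and \eqref{products} give $\|\beta\|_{-1}\leq C_0\ell\|\beta\|_0$. So, for small $\eps$, at least half of the norm of $\beta$ is carried by frequencies $|k|\geq1/(C_0\ell)$. Summing the Fourier estimate over these frequencies yields
\begin{equation}\label{macro control}
\tn{h}_{0,+}\leq C_0\kappa^{-1}\big(X+\tn{S}_{0,-}\big).
\end{equation}

\subsection*{Step 2 (energy estimate)}
Test the equation with $h/\cM$. Since $\theta<\Theta$ on $\cK$, we have $\eta\omega_\Theta\leq\cM\leq C_0\omega_\Theta$ and $|\cT\cM|\leq C(\eta)(1+\eps|\pa_tV|)\cM$. By \eqref{coercivity},
\[
X^2\leq\big(C_0\delta(\eta)+\eps C(\eta)\big)\tn{h}_0^2+C(\eta)\Big(\eps^2\|h(0)\|_0^2+\tn{S}_{0,-}\tn{h}_{0,+}+\eps^2\!\int_0^T\!\|\pa_tV\|_2\|h\|_0^2\,\md t\Big).
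\]
Insert \eqref{macro control}. Choose $\eta$ so that $\delta(\eta)/\kappa^2$ is small, and then take $\eps$ small. The first term on the right is absorbed. The resulting inequality holds on every interval $[0,t]$, so Gronwall's lemma and \eqref{hyp Vt} give \eqref{kinetic L2}.

If $h$ is microscopic, so are its derivatives in $x$. Apply \eqref{kinetic L2} with $\kappa=1$ to the derivatives of order $0$, $1$ and $2$ in turn. By \eqref{products}, the commutators with $L$ are controlled by the previous order. This proves \eqref{kinetic H2}.
\end{proof}

\subsection{The viscous acoustic problem}

\begin{lemma}\label{Lem acoustic}
Let $Y\in L^2_tH^1$ solve $A\pa_tY+\eps^{-1}\cA Y-B_{kl}\pa_k\pa_lY=S$. Then
\begin{equation}\label{acoustic L2}
\frac12\frac{\md}{\md t}\int AY\cdot Y\,\md x+\frac1{C_0}\|Y\|_1^2\leq C_0(1+\|\pa_tV\|_2)\|Y\|_0^2+\int S\cdot Y\,\md x .
\end{equation}
If $Y$ is smooth in $x$ and $\|V\|_3+\|\pa_tV\|_1\leq N$ on $[0,T]$, then
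\begin{equation}\label{acoustic H2}
\sup\|Y\|_2+\tn{Y}_3\leq C_0\big(\|Y(0)\|_2+\tn{S}_1\big)+\sqrt T\,C(N)\sup\|Y\|_2 .
\end{equation}
The same statements hold for $\Sigma\pa_tY-\Sigma\tilde D\Delta Y=S$, with $\Sigma$ in place of $A$.
\end{lemma}

\begin{proof}
The operator $\cA$ is skew-symmetric. So \eqref{acoustic L2} follows from Lemma \ref{Lem elliptic} and G\aa rding's inequality. With \eqref{hyp Vt} it gives
\begin{equation}\label{acoustic int}
\sup\|Y\|_0+\tn{Y}_1\leq C_0\big(\|Y(0)\|_0+\tn{S}_{-1}\big).
\end{equation}
Ordinary derivatives would produce commutators of size $1/\eps$. We use instead
\[
\cP(q,w)=(A^{-1}\cA)^2(q,w)-\big(0,\ \curl(a^{-1}\rho^{-2}\curl(\rho w))\big).
\]
Since $\dv\curl=0$ and $\curl\nabla=0$, both products of the last term with $A^{-1}\cA$ vanish. Thus $\cP$ commutes with $A^{-1}\cA$. Moreover,
\[
\cP Y=(a\rho)^{-1}\Delta Y+\cP_1Y,\qquad\cP_1Y=\Phi\nabla V\nabla Y+(\Phi\nabla^2V+\Phi\nabla V\nabla V)Y .
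\]
The operator $\cP_1$ maps $H^k$ to $H^{k-1}$, with norm $C_0$ for $k=0,1$ and $C(N)$ for $k=2$. Hence
\[
\|Y\|_2\leq C_0(\|\cP Y\|_0+\|Y\|_0),\qquad\|Y\|_3\leq C_0\|\cP Y\|_1+C(N)\|Y\|_2 .
\]
The function $\cP Y$ solves the same equation as $Y$, with source
\[
A\big(\cP A^{-1}S+[\pa_t,\cP]Y+[\cP,A^{-1}B_{kl}\pa_k\pa_l]Y\big).
\]
In $H^{-1}$, the first term is at most $C_0\|S\|_1$. The leading parts of the second are $\Phi\pa_tV\nabla^2Y$, $\Phi\nabla\pa_tV\nabla Y$ and $\Phi\nabla^2\pa_tV\,Y$. It is at most $C(N)\|Y\|_2$, because $L^{3/2}\subset H^{-1}$ and $H^2$ multiplies $H^{-1}$. In the third, the terms of order four cancel because the principal part of $\cP$ is scalar, and it has the same bound. Applying \eqref{acoustic int} to $Y$ and $\cP Y$ gives \eqref{acoustic H2}. For the last statement take $\cP=\Delta$.
\end{proof}

\section{Estimates uniform in the Knudsen number}\label{Sec uniform}

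For a solution decomposed as in \eqref{decomposition}, define
\begin{equation}\label{norm}
\cN=\cN(T)=\sup\big(\|V\|_3+\|f\|_2+\eps\|f\|_3\big)+\tn{f}_{3,+}+\tn{g}_{2,+}.
\end{equation}
This quantity is finite and continuous in $T$.

\begin{proposition}\label{Prop uniform}
Given $\cK$ and $\Lambda$, there are increasing functions $C_1$ and $C_2$ with the following property. If $F\in\cX_T$ solves \eqref{BE}, $V$ satisfies \eqref{hyp V} and $(\sqrt T+\eps)\,C_2(\cN(T))\leq1$, then
\[
\cN(T)\leq C_1(\cN(0)).
\]
The same bound holds for $\sup\|\pa_tV\|_1$, $\tn{\pa_tV}_2$, $\tn{JV}_4$ and $\eps^{-1}\tn{J^cV}_3$, with $\kappa$ depending only on $\cK$ and $\Lambda$.
\end{proposition}

\begin{proof}
The number $\kappa$ is chosen in the last step, and $C_0$ never depends on it. We write $\rr$ and $\RR$ for any quantities of the form
\[
\rr=(\sqrt T+\eps)\,C(\cN,\kappa),\qquad\RR=C(\cN(0),\kappa)+C_0\kappa\,\cN+\rr .
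\]
The aim is to prove $\cN\leq\RR$. A term bounded by $C(\cN,\kappa)$ at each time contributes $\rr$ to a norm in $L^2(0,T)$.

\subsection*{Step 1 (preliminary bounds)}
Since $Ay=\theta\la\chi f\ra$, \eqref{products} gives $\|y\|_2\leq C_0\|f\|_2$ and $\|y\|_3\leq C_0\|f\|_3+C(\cN)$. Apply $\Pi$ to \eqref{eq cons}, and absorb $\eps q\Phi\pa_tV$ using that $\eps\cN$ is small. This bounds $\pa_tV$ in terms of $\dv\la v\psi f\ra$ and $|\mathfrak{p}[V]|\leq C_0$. Next, \eqref{eq y} can be written as
\[
\eps A\pa_ty=-\theta\la\chi\,v\cdot\nabla f\ra-(a\mathfrak{p}[V],0)-\eps\,\Phi\pa_tV\,y .
\]
We obtain
\begin{equation}\label{prelim}
\begin{gathered}
\sup\big(\|\pa_tV\|_1+\eps\|\pa_tV\|_2+\|y\|_2+\eps\|y\|_3+\|z\|_2+\eps\|g\|_2\big)\leq C(\cN),\\
\tn{\pa_tV}_2+\tn{y}_3+\eps\tn{\pa_ty}_2\leq C_0\cN+\rr .
\end{gathered}
\end{equation}
In particular, \eqref{hyp Vt} holds if $C_2$ is large enough. From $f=f_1+\eps g$ we get $\tn{f}_{2,+}\leq\rr$. Lemma \ref{Lem bilinear} and Sobolev embeddings then give
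\begin{equation}\label{Q small}
\begin{gathered}
\tn{Q(f,f)}_{2,-}\leq C\sup\|f\|_2\,\tn{f}_{2,+}\leq\rr,\\
\eps\tn{Q(f,f)}_{3,-}\leq C\eps\sup\|f\|_2\,\tn{f}_{3,+}+C\eps\sup\|f\|_3\,\tn{f}_{2,+}\leq\rr .
\end{gathered}
\end{equation}

\subsection*{Step 2 (high frequencies)}
Let $|\beta|=3$ and $h=J^c\pa^\beta F$. Since $Q(F,F)=\eps Lf+\eps^2Q(f,f)$,
\[
\eps\cT h-Lh=-[J,L]\pa^\beta F-J^c(L\pa^\beta M)+\eps J^c[\pa^\beta,L]f+\eps^2J^c\pa^\beta Q(f,f).
\]
Each term on the right is at most $\eps\rr$ in the norm $\tn{\cdot}_{0,-}$. For the first, use \eqref{commutator} and $\tn{F}_{3,+}\leq\rr$. For the second, the identity $LM'=0$ shows that $L\pa^\beta M$ contains no third derivative of $V$. It is therefore bounded in $H^1(\cH^-)$ by $C(\cN)$, and \eqref{Bernstein} applies. For the last two, use \eqref{products}, $\tn{f}_{2,+}\leq\rr$ and \eqref{Q small}. By \eqref{kinetic L2},
\[
\sup\|J^cF\|_3+\eps^{-1}\tn{J^cF}_{3,+}\leq C(\cN(0),\kappa)+\rr .
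\]

Each of $V$, $\eps y$ and $M$ has the form $\Xi(U,\bar p)$, with $\Xi$ smooth and $U=\la\Psi F\ra$. The difference $\pa^\beta\Xi-\pa_U\Xi\,\pa^\beta U$ is bounded in $H^1$ by $C(\cN)$. Using \eqref{Bernstein}, and \eqref{commutator} with $U$ in place of $V$, we get at each time
\[
\|J^cV\|_3+\eps\|J^cy\|_3+\|J^cM\|_{3,+}\leq C_0\|J^cF\|_3+\ell\,C(\cN).
\]
Similarly, $\eps g=f-M\chi\cdot y-G_k\pa_kV$ gives
\[
\eps\|J^cg\|_{2,+}\leq C_0\big(\ell\|J^cf\|_{3,+}+\ell\|J^cy\|_3+\|J^cV\|_3\big)+\ell\,C(\cN).
\]
Since $\eps f=F-M$, we conclude that
\begin{multline}\label{high}
\sup\big(\|J^cV\|_3+\|J^cf\|_2+\eps\|J^cf\|_3\big)\\
+\eps^{-1}\tn{J^cV}_3+\tn{J^cf}_{3,+}+\tn{J^cg}_{2,+}\leq C(\cN(0),\kappa)+\rr .
\end{multline}

\subsection*{Step 3 (low frequencies of $V$)}
Apply $J$ to \eqref{eq V}. The commutator $[J,\tilde D]\Delta V$ and the first four terms on the right contribute $\rr$ in the norm $\tn{\cdot}_2$. By \eqref{Bernstein}, the last term contributes at most $3\kappa\tn{\Pi\dv\la v\psi g\ra}_1\leq C_0\kappa\cN$. Thus
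\[
\tn{\pa_tJV-\tilde D\Delta JV}_2\leq C_0\kappa\cN+\rr .
\]
Apply the last statement of Lemma \ref{Lem acoustic} to $Y=\pa_kJV$. The additional source $\pa_k\tilde D\,\Delta JV$ is bounded in $H^1$ by $C(\cN)$. Therefore
\begin{equation}\label{low V}
\sup\|JV\|_3+\tn{JV}_4+\tn{J\pa_tV}_2\leq\RR .
\end{equation}

We also need bounds on $y_*$. By \eqref{def d}, $d=\Phi\Delta V+d_1$, where $d_1=\Phi\nabla V\nabla V-a\mathfrak{p}[V]$ satisfies $\|d_1\|_1\leq C_0$ and $\|d_1\|_2\leq C(\cN)$. By \eqref{prelim}, $\|\pa_td-\Phi\Delta\pa_tV\|_0\leq C(\cN)$. Write $\Phi\Delta\pa_tV=\dv(\Phi\nabla\pa_tV)-\nabla\Phi\cdot\nabla\pa_tV$, and commute $J$ with the coefficients by \eqref{commutator}. Then \eqref{low V} gives
\begin{equation}\label{low ystar}
\sup\|Jy_*\|_2+\tn{Jy_*}_3+\tn{J\pa_ty_*}_1\leq\RR .
\end{equation}

\subsection*{Step 4 (low frequencies of the remainder)}
Let $W=g-H_k\pa_ky$. It is microscopic, and $\tn{W}_{2,+}\leq C_0\cN+\rr$. Since $\bP^\perp\cT W=\cT W-\bP(v\cdot\nabla W)$, equation \eqref{eq g} and the definition of $H_k$ give
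\[
\eps\cT W-LW=\eps\bP(v\cdot\nabla W)-\bP^\perp\big(\cT(M\chi)\cdot y+\cT(G_k\pa_kV+\eps H_k\pa_ky)\big)+Q(f,f).
\]
The right-hand side has the form $\Phi\nabla^2V+\eps S_1+S_2$, where
\[
S_1=\bP(v\cdot\nabla W)+\Phi\nabla\pa_tV+\Phi\nabla^2y+\Phi\nabla(\eps\pa_ty).
\]
The term $S_2$ is the sum of $Q(f,f)$ and products $\Phi\phi_1\phi_2$, with $\phi_1\in\{\nabla V,\eps\pa_tV\}$ and $\phi_2\in\{\nabla V,y,\eps\nabla y\}$. By \eqref{prelim} and \eqref{Q small},
\[
\tn{S_2}_{2,-}\leq\rr,\qquad\eps\tn{JS_1}_{2,-}\leq3\kappa\tn{S_1}_{1,-}\leq C_0\kappa\cN+\rr .
\]
By \eqref{commutator} and \eqref{low V}, $\tn{J(\Phi\nabla^2V)}_{2,-}\leq\RR$ and $\tn{[J,L]W}_{2,-}\leq\rr$. Applying \eqref{kinetic H2} to $JW$, we get
\begin{equation}\label{low W}
\eps\sup\|JW\|_2+\tn{JW}_{2,+}\leq\RR .
\end{equation}

\subsection*{Step 5 (low frequencies of the acoustic variables)}
Insert $g=H_l\pa_ly+W$ in \eqref{eq y} and apply $AJA^{-1}$. This gives
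\[
A\pa_tJz+\eps^{-1}\cA Jz-B_{kl}\pa_k\pa_lJz=B_{kl}\pa_k\pa_lJy_*-A\pa_tJy_*-\theta\la\chi\,v\cdot\nabla JW\ra+S_3 .
\]
Here $A^{-1}S_3$ is a sum of terms of the forms
\[
\eps^{-1}[J,A^{-1}]\cA z,\qquad[J,\Phi]\nabla^2y,\qquad J(\Phi\nabla V\nabla y+\Phi\pa_tV\,y),\qquad[J,\Phi]\nabla W .
\]
By \eqref{commutator} and \eqref{prelim}, the first three are bounded in $H^1$ by $C(\cN,\kappa)$, and the last by $\ell\,C(\cN)\|W\|_2$. So $\tn{S_3}_1\leq\rr$. Now \eqref{acoustic H2}, \eqref{low ystar} and \eqref{low W} yield
\begin{equation}\label{low y}
\sup\|Jy\|_2+\tn{Jy}_3\leq\RR .
\end{equation}

\subsection*{Step 6 (conclusion)}
Commute $J$ with the coefficients in $f_1=M\chi\cdot y+G_k\pa_kV$ and $g=H_k\pa_ky+W$. From \eqref{low V}, \eqref{low W}, \eqref{low y} and \eqref{Bernstein},
\[
\sup\big(\|Jf_1\|_2+\eps\|Jg\|_2\big)+\tn{Jf_1}_{3,+}+\tn{Jg}_{2,+}\leq\RR .
\]
By \eqref{Bernstein} again, $\sup(\|Jf\|_2+\eps\|Jf\|_3)+\tn{Jf}_{3,+}\leq\RR$. Adding \eqref{high} and \eqref{low V}, we obtain
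\[
\cN\leq C(\cN(0),\kappa)+C_0\kappa\,\cN+(\sqrt T+\eps)\,C(\cN,\kappa).
\]
Fix $\kappa$ so that $C_0\kappa\leq1/2$. Then take $C_2$ so large that the terms $\rr$ are at most $1$ and the smallness conditions used above hold. The additional bounds are \eqref{prelim}, \eqref{high} and \eqref{low V}.
\end{proof}

\section{Diffusion limit of solutions to the Boltzmann system}\label{Sec limit}

We consider initial data
\begin{equation}\label{data}
F_0=M_{V_0}+\eps f_0\geq0,\qquad\nabla p(V_0)=0,\qquad\|V_0\|_3+\|f_0\|_2+\eps\|f_0\|_3\leq N_0 .
\end{equation}
Solutions are decomposed as in Section \ref{Sec decomposition}, with $\bar p(0)=p(V_0)$.

\subsection{Existence on a uniform time interval}

\begin{theorem}\label{Th existence}
Let the kernels satisfy the assumptions of Section \ref{Sec kernel}. Let $\Theta$ and $N_0$ be any positive numbers, and let $\cK_0$ be any compact subset of $\{V\in\mathcal{U}:\theta<\Theta\}$. There exist $T_0,\eps_0,C>0$ with the following property. For every $\eps\leq\eps_0$ and every datum \eqref{data} with $V_0(x)\in\cK_0$, the Boltzmann system \eqref{BE} has a unique solution $F\in\cX_{T_0}$. It is nonnegative, and
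\[
F=M_V+\eps f,\qquad\cN(T_0)\leq C .
\]
\end{theorem}

\begin{proof}
By the smoothness of the decomposition, $\|V(0)-V_0\|_2\leq C\eps$ and $\cN(0)\leq N_1$, with constants depending only on $\cK_0$ and $N_0$. Let $\cK$ be a compact neighbourhood of $\cK_0$ in $\{\theta<\Theta\}$, and choose $\Lambda=\Lambda(N_0)\geq\|V_0\|_{W^{2,4}}+1$. Put $N=N_1+2C_1(N_1)$.

Consider the solution given by Lemma \ref{Lem local}, on the largest interval $[0,t]\subset[0,T_0]$ where $\cN\leq N$ and \eqref{hyp V} hold. If $(\sqrt{T_0}+\eps_0)C_2(N)\leq1$, Proposition \ref{Prop uniform} gives $\cN(t)<N$. The bound on $\pa_tV$ and interpolation between $H^1$ and $H^3$ give $\|V-V_0\|_{W^{2,4}}\leq C(T_0+\eps_0)^{1/8}$. So \eqref{hyp V} holds with a margin when $T_0$ and $\eps_0$ are small. Finally, $\nu[F]\geq\nu[M]-C\eps\nu\geq c\nu$. By continuity and Lemma \ref{Lem local}, $t=T_0$.
\end{proof}

\subsection{Comparison with a macroscopic flow}
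For fields $V$ and $y$, with $f_2$ from \eqref{f1 f2}, let
\[
\cY(V,y)=\theta\big\la\chi\,\big(\pa_t(M\chi\cdot y)+v\cdot\nabla f_2\big)\big\ra .
\]
Writing $(\nabla V,y)^2$ for quadratic terms in $\nabla V$ and $y$, we have
\begin{equation}\label{Y structure}
\cY(V,y)=A\pa_ty-B_{kl}\pa_k\pa_ly+\Phi\pa_tV\,y+\Phi\nabla V\nabla y+\Phi\nabla\big(\Phi\nabla^2V+\Phi(\nabla V,y)^2\big).
\end{equation}
If $y=(0,w)$, then $f_1$ is odd in $v$ and $f_2$ is even. In that case
\begin{equation}\label{Y limit}
\cY(V,(0,w))=\big(0,\ \pa_t(\rho w)+\dv\la mv\otimes v\,f_2\ra\big).
\end{equation}

\begin{proposition}\label{Prop comparison}
Consider solutions of \eqref{BE} on a fixed interval $[0,T]$. Suppose that $V\in\cK$, and that $\cN(T)$ is bounded as $\eps\to0$. Let $(\bar V,\bar w)$ be a regular solution of \eqref{MS}. Set
\[
\bar y=(0,\bar w),\qquad X=V-\bar V,\qquad\zeta=z-(\bar y-y_*[\bar V]),\qquad\bar\cY=\cY(\bar V,\bar y)\in L^2_tL^2 .
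\]
Then, with $C$ independent of $\eps$,
\begin{equation}\label{comparison}
\sup\big(\|X\|_1^2+\|\zeta\|_0^2\big)\leq C\Big(\|X(0)\|_1^2+\|\zeta(0)\|_0^2+\eps^2+\sup_t\Big|\int_0^t\!\!\int\bar\cY\cdot\zeta\Big|\Big).
\end{equation}
\end{proposition}

\begin{proof}
We use the bounds \eqref{prelim} throughout.

\subsection*{Step 1 (slow variables)}
By \eqref{def d}, $\|y_*[V]-y_*[\bar V]\|_k\leq C\|X\|_{k+1}$ for $k=0,1$. Subtracting the two equations \eqref{eq V} gives
\begin{equation}\label{X equation}
\|\pa_tX-\tilde D(V)\Delta X\|_0\leq C\big(\|X\|_1+\|w-\bar w\|_0+\eps+\eps\|g\|_1\big).
\end{equation}
Apply the parabolic version of \eqref{acoustic L2} to $X$ and $\nabla X$. Gronwall's lemma yields
\begin{equation}\label{X estimate}
\sup_{[0,t]}\|X\|_1^2+\int_0^t\big(\|X\|_2^2+\|\pa_tX\|_0^2\big)\leq C\Big(\|X(0)\|_1^2+\eps^2+\int_0^t\|\zeta\|_0^2\Big).
\end{equation}

\subsection*{Step 2 (closure of the equation for $y$)}
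By \eqref{eq g} and \eqref{f1 f2},
\[
L(g-f_2)=\eps^2\pa_tg+\eps\big(\bP^\perp(\pa_tf_1+v\cdot\nabla g)-Q(f+f_1,g)\big).
\]
The term $\bP^\perp\pa_tf_1$ does not contain $\pa_ty$. So the last parenthesis is bounded in $L^2_tH^1(\cH^-_{2\Theta})$. Invert $L$ on this space and substitute in \eqref{eq y}. We obtain
\begin{equation}\label{closure}
\cY(V,y)+\eps^{-1}\cA z+\eps A\pa_t\varpi=O(\eps)\ \text{ in }L^2_tL^2,\qquad\varpi=\eps\,\theta A^{-1}\la\chi\,v\cdot\nabla L^{-1}g\ra .
\end{equation}
Here $\sup\|\varpi\|_1\leq C$ and $\tn{\varpi}_1\leq C\eps$.

\subsection*{Step 3 (energy estimate)}
By \eqref{Y structure}, $\cY(V,y)-\bar\cY=A\pa_t\zeta-B_{kl}\pa_k\pa_l\zeta+S$, where $A$ and $B_{kl}$ are evaluated at $V$. We claim that
\begin{equation}\label{S estimate}
\|S\|_{-1}\leq C\big(\|X\|_2+\|\pa_tX\|_0+\|\zeta\|_0+\|\pa_t\bar w\|_0\|X\|_1\big).
\end{equation}
The last term bounds $(A(V)-A(\bar V))\pa_t\bar y$. To treat $A\pa_t(y_*[V]-y_*[\bar V])$, consider the linearization of $d$ at $V$. It is a second order operator, plus an operator of rank one. By duality it maps $L^2$ to $H^{-2}$, and this operator is Lipschitz in $V$ for the $H^2$ distance. Hence $\|\pa_t(d[V]-d[\bar V])\|_{-2}\leq C(\|\pa_tX\|_0+\|X\|_2)$. The other terms are bounded by $C(\|X\|_2+\|\pa_tX\|_0+\|y-\bar y\|_0)$, using \eqref{products} and $L^{3/2}\subset H^{-1}$. This proves \eqref{S estimate}.

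Since $\dv\bar w=d[\bar V]$, we have $\cA\zeta=\cA z$. So $Y=\zeta+\eps\varpi$ satisfies
\[
A\pa_tY+\eps^{-1}\cA Y-B_{kl}\pa_k\pa_lY=-\bar\cY-S+\cA\varpi+O(\eps),
\]
where $\tn{\cA\varpi}_0\leq C\eps$. Combining \eqref{acoustic L2}, \eqref{X estimate}, \eqref{S estimate} and Gronwall's lemma gives \eqref{comparison}.
\end{proof}

\subsection{The limit}
Fix $V_0\in H^3$, with values in $\mathcal{U}$, uniform pressure and $\theta(V_0)<\Theta$. Let $F_0^\eps=M_{V_0}+\eps f_0^\eps$ satisfy \eqref{data}, with $N_0$ independent of $\eps$. We say that the data \emph{carry no sound waves} if
\begin{equation}\label{prepared}
p'(V_0)\cdot\la\psi f_0^\eps\ra\to0\quad\text{and}\quad\la mv\,f_0^\eps\ra\to\rho(V_0)w_0\quad\text{in }L^2,\qquad\text{with}\quad\dv w_0=d[V_0].
\end{equation}
This puts no condition on the microscopic part of $f_0^\eps$.

\begin{theorem}\label{Th limit}
Let $F^\eps=M_{V^\eps}+\eps f^\eps$ be the solutions given by Theorem \ref{Th existence}.
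\begin{itemize}
\item[(a)] Every sequence $\eps\to0$ has a subsequence along which
\begin{equation}\label{convergence}
\sup\|F^\eps-M_V\|_2\to0,\qquad\frac1\eps\int vF_i^\eps\,\md v\,\md I\rightharpoonup n_iu_i\quad\text{in }L^2_tH^2
\end{equation}
on $[0,T_0]$, where the limit is a regular solution of the Maxwell--Stefan--Fourier system \eqref{MS explicit} with $V(0)=V_0$.
\item[(b)] For every $w_0\in H^2$ with $\dv w_0=d[V_0]$, the system \eqref{MS explicit}--\eqref{NS explicit} has a unique maximal regular solution $(V,w)$ with datum $(V_0,w_0)$. It is defined on an interval $[0,T^*)$, with $T^*>0$.
\item[(c)] Assume \eqref{prepared}. Let $T<T^*$ be such that the solution in \textup{(b)} has $\theta<\Theta$ on $[0,T]$. Then $F^\eps$ exists on $[0,T]$ for all small $\eps$, with $\cN(T)$ bounded. Both limits in \eqref{convergence} hold strongly on $[0,T]$, for the whole family. Moreover,
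\[
f^\eps\to\frac{mv\cdot w}{\theta}\,M_V+L_V^{-1}(v\cdot\nabla M_V)\qquad\text{in }L^2(0,T;H^2(\mathbb{T}^3;\cH)).
\]
\end{itemize}
\end{theorem}

\begin{proof}
There are four steps.

\subsection*{Step 1 (compactness)}
By Proposition \ref{Prop uniform} and the Arzel\`a--Ascoli theorem, a subsequence of $V^\eps$ converges in $C([0,T_0];H^2)$ to a field $V$, with $V(0)=V_0$. The bounds on $JV^\eps$ and $J^cV^\eps$ show that $V\in L^2_tH^4$ and that $V^\eps\to V$ in $L^2_tH^3$. We may also assume that $w^\eps\rightharpoonup w$ weakly-$*$ in $L^\infty_tH^2\cap L^2_tH^3$. Passing to the limit in \eqref{eq cons} gives \eqref{MS} and \eqref{convergence}.

It remains to bound $\pa_tw$. The velocity component of \eqref{eq y} is
\[
\pa_t(\rho^\eps w^\eps)+\eps^{-1}\nabla q^\eps+\dv\la mv\otimes v\,g^\eps\ra=0 .
\]
Let $\mathbb{P}$ be the Leray projector. Then $\mathbb{P}(\rho^\eps w^\eps)$ is bounded in $H^1_tL^2$, so $\mathbb{P}(\rho w)$ belongs to this space. So does $\nabla\Delta^{-1}d[V]$, and $w-\nabla\Delta^{-1}d[V]$ is divergence free. By the Lax--Milgram lemma, $\mathbb{P}\rho$ is invertible on divergence free fields, and $\pa_t\rho\in L^2_tL^\infty$. Hence $\pa_tw\in L^2_tL^2$, which proves (a).

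\subsection*{Step 2 (momentum equation)}
Assume \eqref{prepared}. Then $w(0)-w_0$ is divergence free and $\mathbb{P}(\rho(V_0)(w(0)-w_0))=0$, so $w(0)=w_0$. Also $q^\eps(0)=p'(V_0)\cdot\la\psi f_0^\eps\ra+O(\eps)\to0$ in $L^2$.

Apply Proposition \ref{Prop comparison} with $(\bar V,\bar w)=(V,w)$. The initial terms tend to zero. By \eqref{Y limit}, the integral involves only the velocity component of $\zeta$, which converges weakly to zero. The integral is equicontinuous in $t$, so it tends to zero uniformly. Thus $y^\eps\to(0,w)$ in $L^\infty_tL^2$, and $\cY(V^\eps,y^\eps)\to\bar\cY$ in the sense of distributions. Testing the velocity component of \eqref{closure} with divergence free fields gives \eqref{NS}.

Given $w_0$ as in (b), the data $F_0^\eps=M_{V_0}(i,v-\eps Jw_0,I)$, with $\kappa=1$, satisfy \eqref{data} and \eqref{prepared} for every $\Theta>\max\theta(V_0)$. This proves local existence in (b).

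\subsection*{Step 3 (convergence to a given solution)}
Assume \eqref{prepared}, and let $(V,w)$ be any regular solution of \eqref{MS}--\eqref{NS} on $[0,T]$ with datum $(V_0,w_0)$. Suppose that $F^\eps$ exists on some $[0,t_1]\subset[0,T]$, with the bounds of Proposition \ref{Prop uniform}. Now $\bar\cY=(0,-\nabla\pi)$. By \eqref{eq y}, $\cA\zeta=\cA z^\eps\to0$ in the sense of distributions. So every weak limit of the velocity component of $\zeta$ is divergence free, and the integral in \eqref{comparison} again tends to zero.

Thus $(V^\eps,y^\eps)\to(V,(0,w))$ in $L^\infty_t(H^1\times L^2)$. By interpolation with the uniform bounds, the convergence holds also in $L^2_t(H^3\times H^2)$, and $V^\eps\to V$ in $L^\infty_tH^2$. By \eqref{decomposition}, all the limits stated in (c) hold on $[0,t_1]$.

\subsection*{Step 4 (continuation)}
Let $(V,w)$ be as in Step 3, with $\theta<\Theta$. Let $\bar f$ be the function $f_1$ built from $V$ and $(0,w)$, and put
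\[
N_0^*=1+\sup_{[0,T]}\big(\|V\|_3+\|\bar f\|_2\big).
\]
Let $T_1$ be the time given by Theorem \ref{Th existence} for $N_0^*$ and a compact neighbourhood of the range of $V$. By Step 3,
\[
\int_0^{t_1}\big(\|V^\eps-V\|_3^2+\|f^\eps-\bar f\|_2^2+\eps^2\|f^\eps\|_3^2\big)\,\md t\to0 .
\]
For small $\eps$ there is therefore a time $t^\eps\in[0,t_1]$, with $t^\eps>t_1-T_1/2$, at which $F^\eps$ satisfies \eqref{data} with the constant $N_0^*$. Restarting at $t^\eps$ extends the solution, its decomposition and the bounds up to time $t_1+T_1/2$. Beginning with $t_1=\min\{T_0,T\}$, finitely many such steps reach $T$.

Finally, two regular solutions with the same datum are both limits of the family constructed in Step 2, once $\Theta$ is taken above both temperatures. Hence they coincide. This completes the proof of (b) and (c).
\end{proof}

\begin{remark}[Planar mixing]
A gas initially at rest, with uniform pressure and arbitrary composition and temperature, corresponds to $f_0=0$. It is covered by part (a), although \eqref{prepared} generally fails. If $V_0$ depends only on $x_1$, the whole family $V^\eps$ converges. Indeed, $w_1$ is then determined by $\pa_1w_1=d[V]$ and the conservation law $\int\rho w_1\,\md x=0$. So two limit points satisfy $\|w_1-\bar w_1\|_0\leq C\|V-\bar V\|_1$. Only this component of the velocity enters \eqref{X equation}, and that estimate with $\eps=0$ shows that $V=\bar V$. For general three-dimensional data with sound waves, we do not identify the equation for the divergence free part of $w$.
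\end{remark}

\begin{remark}[The isothermal equations]
Suppose that the $\mathcal{B}_{ij}$ are constants. Testing $L\cG=v\cdot\nabla M$ with $m_iv1_i$ gives
\[
\tau_i=0,\qquad k_{ij}=\mu_{ij}\,n_in_j\int\mathcal{B}_{ij}d_{ij}\,\md\sigma\,\md r\,\md R .
\]
A constant temperature is then compatible with the energy equation, and \eqref{MS explicit} reduces to the classical isothermal Maxwell--Stefan system. For general kernels, a constant temperature is compatible with \eqref{MS explicit} only if $\dv\sum_i\tau_iu_i=0$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Ala} T. Alazard. Low Mach number limit of the full Navier--Stokes equations. \emph{Arch. Ration. Mech. Anal.}, 180, 2006.

\bibitem{AC2} R. Alonso and M. \v Coli\'c. Regularity theory for the space homogeneous polyatomic Boltzmann flow. arXiv:2510.10523.

\bibitem{AGC} R. Alonso, I. M. Gamba, and M. Pavi\'c-\v Coli\'c. The Cauchy problem for Boltzmann bi-linear systems: the mixing of monatomic and polyatomic gases. arXiv:2304.06005.

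\bibitem{AL} R. Alonso and Z. Li. Well-posedness and time-asymptotic of Boltzmann equations for monatomic and polyatomic mixtures. arXiv:2511.15185.

\bibitem{AC} R. Alonso and M. Pavi\'c-\v Coli\'c. Integrability propagation for a Boltzmann system describing polyatomic gas mixtures. arXiv:2305.06749.

\bibitem{ABSS} B. Anwasia, M. Bisi, F. Salvarani, and A. J. Soares. On the Maxwell--Stefan diffusion limit for a reactive mixture of polyatomic gases in non-isothermal setting. \emph{Kinet. Relat. Models}, 13, 2020.

\bibitem{Ber} N. Bernhoff. Compactness property of the linearized Boltzmann collision operator for a mixture of monatomic and polyatomic species. \emph{J. Stat. Phys.}, 191, 2024.

\bibitem{BB} A. Bondesan and M. Briant. Stability of the Maxwell--Stefan system in the diffusion asymptotics of the Boltzmann multi-species equation. \emph{Comm. Math. Phys.}, 382, 2021.

\bibitem{BGPS} L. Boudin, B. Grec, M. Pavi\'c, and F. Salvarani. Diffusion asymptotics of a kinetic model for gaseous mixtures. \emph{Kinet. Relat. Models}, 6, 2013.

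\bibitem{BGS} L. Boudin, B. Grec, and F. Salvarani. The Maxwell--Stefan diffusion limit for a kinetic model of mixtures. \emph{Acta Appl. Math.}, 136, 2015.

\bibitem{BG} M. Briant and B. Grec. Rigorous derivation of the Fick cross-diffusion system from the multi-species Boltzmann equation in the diffusive scaling. \emph{Asymptot. Anal.}, 135, 2023.

\bibitem{Caf} R. E. Caflisch. The fluid dynamic limit of the nonlinear Boltzmann equation. \emph{Comm. Pure Appl. Math.}, 33, 1980.

\bibitem{DEL} A. De Masi, R. Esposito, and J. L. Lebowitz. Incompressible Navier--Stokes and Euler limits of the Boltzmann equation. \emph{Comm. Pure Appl. Math.}, 42, 1989.

\bibitem{DMS} L. Desvillettes, R. Monaco, and F. Salvarani. A kinetic model allowing to obtain the energy law of polytropic gases in the presence of chemical reactions. \emph{Eur. J. Mech. B Fluids}, 24, 2005.

\bibitem{EGMW} R. Esposito, Y. Guo, R. Marra, and L. Wu. Ghost effect from Boltzmann theory. arXiv:2301.09427.

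\bibitem{Gio} V. Giovangigli. \emph{Multicomponent Flow Modeling}. Birkh\"auser, 1999.

\bibitem{GPS} F. Golse, B. Perthame, and C. Sulem. On a boundary layer problem for the nonlinear Boltzmann equation. \emph{Arch. Ration. Mech. Anal.}, 103, 1988.

\bibitem{Grad} H. Grad. Asymptotic theory of the Boltzmann equation, II. In \emph{Rarefied Gas Dynamics}, Vol. I. Academic Press, 1963.

\bibitem{Guo} Y. Guo. The Boltzmann equation in the whole space. \emph{Indiana Univ. Math. J.}, 53, 2004.

\bibitem{HWWY} F. Huang, Y. Wang, Y. Wang, and T. Yang. Justification of diffusion limit for the Boltzmann equation with a non-trivial profile. \emph{Quart. Appl. Math.}, 74, 2016.

\bibitem{KGF} M. N. Kogan, V. S. Galkin, and O. G. Fridlender. Stresses produced in gases by temperature and concentration inhomogeneities. New types of free convection. \emph{Sov. Phys. Usp.}, 19, 1976.

\bibitem{LST} C. D. Levermore, W. Sun, and K. Trivisa. A low Mach number limit of a dispersive Navier--Stokes system. \emph{SIAM J. Math. Anal.}, 44, 2012.

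\bibitem{LYY} T.-P. Liu, T. Yang, and S.-H. Yu. Energy method for Boltzmann equation. \emph{Phys. D}, 188, 2004.

\bibitem{LN} Y.-L. Luo and J.-X. Nie. Global renormalized solutions to Boltzmann systems modeling mixture gases of monatomic and polyatomic species. arXiv:2601.07480.

\bibitem{MS} G. M\'etivier and S. Schochet. The incompressible limit of the non-isentropic Euler equations. \emph{Arch. Ration. Mech. Anal.}, 158, 2001.

\bibitem{MZ} G. M\'etivier and K. Zumbrun. Existence and sharp localization in velocity of small-amplitude Boltzmann shocks. \emph{Kinet. Relat. Models}, 2, 2009.

\bibitem{Sone} Y. Sone, K. Aoki, S. Takata, H. Sugimoto, and A. V. Bobylev. Inappropriateness of the heat-conduction equation for description of a temperature field of a stationary gas in the continuum limit. \emph{Phys. Fluids}, 8, 1996.

\bibitem{TA} S. Takata and K. Aoki. The ghost effect in the continuum limit for a vapor--gas mixture around condensed phases: asymptotic analysis of the Boltzmann equation. \emph{Transport Theory Statist. Phys.}, 30, 2001.

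\end{thebibliography}

\end{document}
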